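\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage[all]{xy}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\restatename}{}
\newtheorem*{restateinner}{\restatename}
\newenvironment{restate}[1]{\renewcommand{\restatename}{#1}\begin{restateinner}}{\end{restateinner}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sm}{\wedge}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TR}{\mathrm{TR}}
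\newcommand{\can}{\mathrm{can}}
\newcommand{\Ext}{\operatorname{Ext}}

\title{Products of beta elements arising from $v_2$-periodic powers of $\beta_1$ on $S/(p,v_1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $\beta_1^{p-2}$ is $v_2$-periodic in $\pi_*(S/(p,v_1))$ at every
prime $p\geq 5$. The same method proves that, for $2\leq m\leq p-2$, a product
$\beta_{s_1}\cdots\beta_{s_m}$ in the stable homotopy groups of spheres is
nonzero if and only if no $s_i$ is divisible by $p$. Products of three or more
beta elements vanish $K(2)$-locally, so we detect them instead in a version of
$\TR$ of the Adams summand that is twisted by an Adams operation. As an
application, we obtain explicit counterexamples to the height 2 telescope
conjecture: the class $\beta_1^2$ is nonzero in $v_2^{-1}\pi_*(S/(p,v_1))$ and
zero in $\pi_*L_{K(2)}(S/(p,v_1))$. The conjecture was first disproved, by a
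different argument, by Burklund, Hahn, Levy, and Schlank.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $p\geq 5$ be a prime. Smith \cite{smith} constructed a $v_2$ self map of
$V=S/(p,v_1)$ and used it to define nonzero elements
$\beta_s\in\pi_{2s(p^2-1)-2p}(S)$ of order $p$, for $s\geq 1$. Toda \cite{toda}
then proved the relations
\begin{align}
cd\,\beta_a\beta_b&=ab\,\beta_c\beta_d &&\text{for }a+b=c+d,\label{eq:toda}\\
\beta_1^p\beta_s&=0&&\text{for }s\geq 2.\label{eq:toda2}
\end{align}
By the first, a product of two or more beta elements vanishes if one of the
indices is divisible by $p$. The second shows that products of length $p+1$ can
vanish even if no index is divisible by $p$. This paper is about the products
that are left.

In a bounded range of stems one can consult tables such as those in
\cite{green}. To treat an infinite $v_2$-periodic family, one usually maps it to
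a computable target of height 2. At $p=3$, Belmont and Shimomura
\cite{belmont-shimomura} constructed such families from a $v_2^9$ self map and
detected them, along with some of their $\beta_1$-multiples, in $\mathit{tmf}$.
Carrick and Davies \cite{carrick-davies} detected many more products by bringing
in Adams operations on $\mathit{tmf}$. For $p\geq5$, products have been studied
on the Adams-Novikov $E_2$ page by Oka, Shimomura, and others; see
\cite{oka-shimomura,shimomura,shimomura2}. These methods have a limit. For
$p\geq 5$ every product of three of the $\beta_s$ vanishes in $\pi_*L_2S$, and
for large $s$ the product $\beta_1^2\beta_s$ vanishes on the Adams-Novikov $E_2$
page for the sphere (Corollary \ref{cor:telescope}). Our main result says that,
in a range of lengths, Toda's first relation is nevertheless the only reason for
a product to vanish.

\begin{restate}{Theorem \ref{thm:products}}
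Let $p\geq 5$ and $2\leq m\leq p-2$. Then
$\beta_{s_1}\beta_{s_2}\cdots\beta_{s_m}$ is nonzero in $\pi_*(S)$ if and only if
none of $s_1,\dots,s_m$ is divisible by $p$.
\end{restate}

In particular, $\beta_a\beta_b\neq0$ exactly when $p\nmid ab$, and
$\beta_1^k\beta_s\neq 0$ whenever $k\leq p-3$ and $p\nmid s$. Most of the work
goes into the following statement about $V$.

\begin{restate}{Theorem \ref{thm:periodic}}
For $p\geq5$ and all $N\geq 0$, the element $v_2^N\beta_1^{p-2}$ is nonzero in
$\pi_*(S/(p,v_1))$.
\end{restate}

The telescope conjecture at height 2 predicted that
$v_2^{-1}\pi_*V\to\pi_*L_{K(2)}V$ is an isomorphism. Theorem
\ref{thm:periodic} shows that $\beta_1^2,\dots,\beta_1^{p-2}$ are nonzero
elements of its kernel. At $p=5$ the first of these is in the 76-stem.

The strategy is as follows. Let $\ell$ be the connective Adams summand and let
$\psi$ be the Adams operation $\psi^{1+p}$. We consider the topological
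Hochschild homology $X_n$ of $\ell$ with coefficients twisted by $\psi^n$. The
rings $X_1,X_p,X_{p^2},\dots$ assemble into a ring spectrum $\TR$, about which we
prove two things.
\begin{enumerate}
\item Multiplication by $v_2$ is injective on $V_*\TR$ in degrees $\geq 2p$. So
any element of $\pi_*V$ in this range with nonzero image in $V_*\TR$ is
$v_2$-periodic.
\item In the homotopy fixed points $V\sm X_p^{hC_p}$, the class $\beta_1$ agrees,
up to a unit and a nilpotent term, with $v_2$ times the $p$th power of the Euler
class. This is forced by the fact that $v_1$ is zero in $X_1/p$ but not in
$X_p/p$. A gap in $V_*X_p$ then shows that $\beta_1^{p-2}\neq0$.
\end{enumerate}

We now compare this with earlier work on the telescope conjecture. Ravenel's
attempted disproof \cite{ravenel-progress} concerned the same complex $V$.
Together with the work of Mahowald, Ravenel, and Shick \cite{MRS}, it suggested
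that the missing classes should be products of the Adams spectral sequence
elements $b_{i,0}$, the first of which detects $\beta_1$. The conjecture was
disproved at all primes and all heights $\geq2$ by Burklund, Hahn, Levy, and
Schlank \cite{BHLS}. At height 2 they show that $L_{T(2)}K(\ell^{hp^k\Z})$ is not
$K(2)$-local, by proving that for $k\gg0$ the action of $\psi^{p^k}$ behaves like
the trivial action. This does not exhibit an element of $\pi_*V$ in the kernel,
and we know of no earlier example.

The idea of combining Adams operations on $\ell$ with trace methods is due to
these authors and to Lee and Levy \cite{lee-levy}, who showed that
$\THH(\ell^{h\Z})$ decomposes as a family over $\Z_p$. Our rings $X_n$ are
modeled on that family. Statement (1) is a quantitative analogue of the
Lichtenbaum-Quillen property for $\ell^{h\Z}$ established in
\cite{lee-levy,BHLS}, and its proof follows the pattern of \cite{hahn-wilson}.
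The new ingredient is (2), which depends on the action of $\psi$ being
nontrivial. We do not use algebraic $K$-theory or the results of \cite{BHLS}. The
only input about $\THH$ beyond its general theory is the calculation of
McClure-Staffeldt and Ausoni-Rognes recalled in Theorem \ref{thm:AR}.

Our methods do not decide the products of length $p-1$ or $p$, and they give
nothing new at $p=3$; see Remark \ref{rmk:limit}.

The paper is organized as follows. Section \ref{sec:notation} fixes notation and
records some facts about beta elements. In Section \ref{sec:twisted} we define the
rings $X_n$ and make the calculations we need. We prove (1) in Section
\ref{sec:TR}. In Section \ref{sec:survival} we prove (2) and deduce Theorem
\ref{thm:periodic}. Theorem \ref{thm:products} is proved in Section
\ref{sec:products}, and Section \ref{sec:telescope} gives the application to the
telescope conjecture.

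\section{Notation and preliminaries}\label{sec:notation}

Fix $p\geq5$ and put $q=2p-2$. All spectra are implicitly $p$-complete. The
symbol $\doteq$ means equality up to a unit in $\F_p$, and $E(-)$ and $P(-)$
denote exterior and polynomial algebras over $\F_p$. We use the cofiber sequences
\[
S\xrightarrow{p}S\to S/p\xrightarrow{j}\Sigma S,\qquad
\Sigma^qS/p\xrightarrow{v_1}S/p\to V\xrightarrow{j_1}\Sigma^{q+1}S/p,
\]
and write $V_*X=\pi_*(V\sm X)$. The spectrum $V$ is a homotopy commutative and
associative ring spectrum \cite{oka}. The $v_2$ self map is multiplication by a
generator $v_2\in\pi_{2p^2-2}V\cong\F_p$, and $\beta_s=jj_1(v_2^s)$. Elements of
$\pi_*S$ and $\pi_*V$ keep their names when mapped along unit maps.

Group actions are understood in the Borel sense. Homotopy fixed point and Tate
spectral sequences are those of the Postnikov tower, and \emph{row $r$} means the
contribution of $\pi_r$. The Tate construction commutes with the limit of the
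Postnikov tower \cite[Lemma I.2.6]{NS}. An equivariant pairing induces a pairing
of Postnikov towers, so the Leibniz rule holds. For $k\geq1$ we write
\[
\hat H^*(C_{p^k};\F_p)=E(u)\otimes P(t^{\pm1}),
\]
where $u$ is in stem $-1$ and the Euler class $t$ is in stem $-2$. We also write
$t$ for the Euler class of the circle group $S^1$.

\begin{theorem}[{\cite{mcclure-staffeldt}, \cite[\S\S2, 4, 5]{AR}}]\label{thm:AR}
~\begin{enumerate}
\item $V_*\THH(\ell)=E(\lambda_1,\lambda_2)\otimes P(\mu)$, where
$|\lambda_1|=2p-1$, $|\lambda_2|=2p^2-1$, and $|\mu|=2p^2$.
\item The Frobenius $V_*\THH(\ell)\to V_*\THH(\ell)^{tC_p}$ is the localization
that inverts $\mu$.
\item In the homotopy fixed point spectral sequence for $V_*\THH(\ell)^{hS^1}$,
the elements $\alpha_1$ and $v_2$ are detected by unit multiples of $t\lambda_1$
and $t\mu$.
\end{enumerate}
\end{theorem}

The next two lemmas are classical in nature. The first describes the images of
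the beta elements in $\pi_*V$.

\begin{lemma}\label{lem:expansion}
There is an element $\kappa\in\pi_{4p^2-2p-4}V$ with $\kappa^2=0$ such that, for
all $s\geq 1$,
\[
\beta_s=s\,v_2^{s-1}\beta_1+\tbinom s2\,v_2^{s-2}\kappa\qquad\text{in }\pi_*V.
\]
\end{lemma}
\begin{proof}
Let $x=1\sm v_2-v_2\sm1\in\pi_{2p^2-2}(V\sm V)$. We first show that $x^3=0$. The
$BP$ Hurewicz image of $x$ is zero, so $x^3$ has Adams-Novikov filtration
$\geq3$. The comodule $BP_*(V\sm V)$ is an iterated extension of copies of
$BP_*/(p,v_1)$ on generators of degrees $0$, $1$, $q+1$, and $q+2$. By
sparseness, an element in the stem $6(p^2-1)$ of $x^3$ has filtration congruent
to $0$, $1$, or $2$ mod $q$. Hence $x^3$ has filtration $\geq q$. On the other
hand, the algebraic Novikov and May spectral sequences show that
$\Ext^f_{BP_*BP}(BP_*,BP_*/(p,v_1))$ vanishes in internal degrees below
$\lfloor f/2\rfloor pq$. So classes of filtration $\geq q$ occur only in stems
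$\geq(p-1)(pq-2)-1$. This exceeds $6(p^2-1)$ for $p\geq5$, so $x^3=0$.

The map $\rho=1\sm jj_1:V\sm V\to\Sigma^{2p}V$ is left $V$-linear, and satisfies
$\rho(1)=0$ and $\rho(1\sm v_2^s)=\beta_s$. Expanding
$1\sm v_2^s=(v_2\sm1+x)^s$ gives the formula, with $\kappa=\rho(x^2)$. Finally,
\eqref{eq:toda} gives $3\beta_2^2=4\beta_1\beta_3$. Substituting
$\beta_2=2v_2\beta_1+\kappa$ and $\beta_3=3v_2^2\beta_1+3v_2\kappa$ leaves
$3\kappa^2=0$.
\end{proof}

\begin{lemma}\label{lem:bracket}
Let $b=|\beta_1|=pq-2$, and let $S^1$ act trivially on $S$. There is an element
$z\in\pi_{b+1}(\tau_{<b}S)^{tS^1}$, represented by $\alpha_1t^{-(p-1)^2}$, whose
image under the boundary map to $\pi_b(\tau_{[b,2p^2]}S)^{tS^1}$ is a unit
multiple of $\beta_1$.
\end{lemma}
\begin{proof}
The only nonzero even stem in degrees $1$ through $2p^2$ is
$\pi_bS=\F_p\{\beta_1\}$. It follows that $\alpha_1t^{-(p-1)^2}$ is a permanent
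cycle in the Tate spectral sequence for $\tau_{<b}S$, and that the target of the
boundary map is $\F_p\{\beta_1\}$. The Tate spectral sequence for $S$ is the
Atiyah-Hirzebruch spectral sequence of a suspension of
$\C P^\infty_{-\infty}$. Here $t^i$ corresponds to the cell of dimension $-2i$,
and $d_q(t^i)\doteq i\,\alpha_1t^{i+p-1}$. The subquotient on the cells of
dimensions $0$ through $(p-1)q$ therefore has a summand with one cell in each of
the dimensions $0,q,\dots,(p-1)q$, in which consecutive cells are attached by unit
multiples of $\alpha_1$. In such a complex, $\alpha_1$ on the top cell kills
$\beta_1$ on the bottom cell. This is Toda's description of $\beta_1$ as the
$p$-fold bracket $\langle\alpha_1,\dots,\alpha_1\rangle$; see
\cite[\S7.1]{green}.
\end{proof}

\section{Twisted topological Hochschild homology}\label{sec:twisted}

The Adams operation $\psi=\psi^{1+p}$ is an $E_\infty$ automorphism of $\ell$,
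and it multiplies $v_1\in\pi_q\ell$ by $g=(1+p)^{p-1}$. Let $\cA$ be the local
system of $E_\infty$ rings on $\R/\Z$ with fiber $\ell$ and monodromy $\psi$. We
use the same letter for its pullback to the $n$-fold cover $\R/n\Z$.

\begin{definition}
For $n\geq1$, let $X_n$ be the colimit of $\cA$ over $\R/n\Z$, formed in
$E_\infty$ rings. The group $C_n$ acts on $X_n$ by deck transformations.
\end{definition}

Let $M_n$ be the $\ell$-bimodule $\ell$, with the action on one side twisted by
$\psi^n$. Then $M_n$ is the $n$-fold tensor power of $M_1$ over $\ell$, and
\[
X_n\simeq M_n\sm_{\ell\sm\ell}\ell=\THH(\ell;M_n)
\]
is the realization of the cyclic bar construction
$[r]\mapsto M_n\sm\ell^{\sm r}$.

For $x\in\R/n\Z$, the Tate diagonal gives an $E_\infty$ map
$\cA_x\to(\bigwedge_y\cA_y)^{tC_p}\to X_{pn}^{tC_p}$, where $y$ runs over the
preimages of $x$ in $\R/pn\Z$. Together these define a $C_n$-equivariant
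$E_\infty$ map
\[
\varphi:X_n\to X_{pn}^{tC_p}.
\]
There is also a description in terms of bimodules. Realizing the Tate diagonals
of the terms of the cyclic bar construction gives a map
\[
\varphi_M:\THH(\ell;M)\to\THH(\ell;M^{\sm_\ell p})^{tC_p},
\]
natural in the bimodule $M$; see \cite[Theorem D]{KMN}. As in the untwisted case
\cite[\S IV.2]{NS}, the underlying map of $\varphi$ is $\varphi_{M_n}$.

The first two lemmas say that certain features of $X_n$ do not depend on the
twist.

\begin{lemma}\label{lem:untwist}
Let $n\geq 1$.
\begin{enumerate}
\item There is a ring isomorphism
$V_*X_n\cong E(\lambda_1,\lambda_2)\otimes P(\mu)$.
\item As a map of graded groups, $\varphi:V_*X_n\to V_*X_{pn}^{tC_p}$ is
isomorphic to the inclusion of $E(\lambda_1,\lambda_2)\otimes P(\mu)$ in
$E(\lambda_1,\lambda_2)\otimes P(\mu^{\pm1})$.
\end{enumerate}
In particular, the cofiber of $V\sm\varphi$ has homotopy only in degrees
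$\leq2p-2$, and $V_eX_{pn}^{tC_p}=0$ unless $e\equiv-1,\,0,\,2p-2$, or $2p-1$ mod
$2p^2$.
\end{lemma}
\begin{proof}
We have $V\sm\ell\simeq H\F_p$, and this $\ell$-module has a unique unital
multiplication up to homotopy. So as a ring spectrum,
\[
V\sm X_n\simeq H\F_p\sm_\ell X_n\simeq H\F_p\sm_{\ell\sm\ell}\ell.
\]
There is only one $E_\infty$ map $\ell\sm\ell\to H\F_p$, so the right side does
not depend on the twist. Thus (1) follows from Theorem \ref{thm:AR}(1).

The source and target of $\varphi_M$ are exact functors of $M$. For the target
this is the usual argument: a cofiber sequence of bimodules induces an equivariant
filtration of $\THH(\ell;M^{\sm_\ell p})$ whose intermediate quotients are induced
from the trivial group. Since $V$ is finite, we get
$V\sm\varphi_M\simeq\varphi_{V\sm M}$. The bimodules $V\sm M_n$ and $V\sm\ell$
both have a single homotopy group, $\pi_0=\F_p$, so they are equivalent. Hence
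$V\sm\varphi_{M_n}\simeq V\sm\varphi_\ell$, and (2) follows from Theorem
\ref{thm:AR}(2).
\end{proof}

Each group $V_eX_n$ has dimension at most one, so $C_{p^k}$ acts trivially on
$V_*X_{p^k}$.

\begin{lemma}\label{lem:alpha-v2}
Let $n=p^k$ with $k\geq1$. The element $\alpha_1$ lifts to
$(\tau_{\geq2p-1}(V\sm X_n))^{hC_n}$, and $v_2$ lifts to
$(\tau_{\geq2p^2}(V\sm X_n))^{hC_n}$. After rescaling $\lambda_1$ and $\mu$, these
lifts are represented by $t\lambda_1$ and $t\mu$.
\end{lemma}
\begin{proof}
Write $\T=\R/n\Z$, and identify it with the unit circle in the standard
representation $\C$ of $C_n$. Let $L$ be the colimit of $\cA$ over $\T$, formed in
spectra. The unit $S\to\cA$ gives an equivariant commutative square
\[
\xymatrix{
\Sigma^\infty_+\T\ar[r]\ar[d]&L\ar[d]\\
S\ar[r]&X_n.
}
\]
Let $Q$ be the pushout of $S$ and $L$ along $\Sigma^\infty_+\T$, with its induced
map to $X_n$.

The fibers of $V\sm\cA$ are $H\F_p$, so the unit identifies $V\sm\cA$ with the
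constant system $\tau_{\leq0}V$. Put $F=\tau_{\geq1}V$. Then $V\sm Q$ is the
cofiber of $F\sm\T_+\to V$. The cofiber of $\T_+\to S^0$ is $S^\C$, so the unit
map restricted to $F$ factors equivariantly as
\[
F\to F\sm S^\C\to V\sm Q\to V\sm X_n.
\]
The first map is the Euler class, and the second is the 1-connective cover of
$V\sm Q$. It follows that for $e>0$, any $x\in\pi_eV$ lifts to
$(\tau_{\geq e+2}(V\sm X_n))^{hC_n}$ and is represented there by
$t\cdot\sigma(x)$, where
\[
\sigma:\pi_eV\cong V_{e+2}Q\to V_{e+2}X_n.
\]

To compute $\sigma$ we may forget the action. The fiber of $\cA$ at the base
point gives a map $\ell\to Q$ with cofiber $\Sigma(\ell/S)$. The induced map
$Q/\ell\to X_n/\ell$ is the inclusion of the 1-simplices of the form $1\sm a$ in
the cyclic bar construction. After smashing with $V$ it becomes
\[
\Sigma V\sm(\ell/S)\to\Sigma H\F_p\sm(\ell/S)\to\THH(\ell;H\F_p)/H\F_p,
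\]
which does not involve $\psi$. The groups containing $\alpha_1$ and $v_2$ are
one-dimensional. So it suffices to know that $\sigma(\alpha_1)$ and $\sigma(v_2)$
are nonzero when $\psi$ is replaced by the identity. In that case the
factorization above is $S^1$-equivariant, and the claim is Theorem
\ref{thm:AR}(3).
\end{proof}

The twist enters the argument only through the following calculation.

\begin{lemma}\label{lem:v1}
The group $\pi_qX_n$ is isomorphic to $\Z_p/n$, generated by $v_1$. In particular,
$v_1$ is zero in $\pi_q(X_1/p)$ and nonzero in $\pi_q(X_p/p)$.
\end{lemma}
\begin{proof}
The spectrum $\ell/S$ is $q$-connective, and there is an extension
\[
0\to\pi_q\ell\to\pi_q(\ell/S)\to\pi_{q-1}S\to0.
\]
Since $H_q(\ell;\F_p)$ is one-dimensional, the middle group is cyclic. So it is a
copy of $\Z_p$, generated by a class $y$ with $py=v_1$. The skeletal filtration of
the cyclic bar construction has quotients
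$\Sigma^rM_n\sm(\ell/S)^{\sm r}$. Therefore $\pi_qX_n$ is the cokernel of the
difference of face maps
\[
\pi_q(\ell/S)=\pi_q(M_n\sm\ell/S)\to\pi_qM_n=\Z_p\{v_1\}.
\]
Up to sign, this map sends $v_1$ to $(g^n-1)v_1$, so it sends $y$ to
$\frac{g^n-1}{p}v_1$. The coefficient has the same $p$-adic valuation as $n$. For
the last statement, note that $(\pi_qX_n)/p$ injects into $\pi_q(X_n/p)$.
\end{proof}

\section{Bounding the $v_2$-torsion in $\TR$}\label{sec:TR}

\begin{definition}
Let $\TR$ be the equalizer of the maps of $E_\infty$ rings
\[
\varphi,\ \can:\ \prod_{k\geq0}X_{p^k}^{hC_{p^k}}\longrightarrow
\prod_{k\geq1}\big(X_{p^k}^{tC_p}\big)^{hC_{p^{k-1}}}.
\]
Here $\varphi$ maps the $k$th factor to the $(k+1)$st, and the canonical map
$\can$ maps the $k$th factor to the $k$th.
\end{definition}

This is the $p$-typical $\TR$ of $\ell$ with coefficients in $M_1$, in the sense
of \cite{KMN}. Projection to the factor $k=1$ gives ring maps
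\begin{equation}\label{eq:ring-maps}
\pi_*V\to V_*\TR\to V_*X_p^{hC_p}.
\end{equation}
Let $W$ be the cofiber of $v_2:\Sigma^{2p^2-2}V\to V$.

\begin{lemma}\label{lem:can}
For $k\geq1$, the map $W_eX_{p^k}^{hC_{p^k}}\to W_eX_{p^k}^{tC_{p^k}}$ is zero for
$e\geq2p^2+2p-1$.
\end{lemma}
\begin{proof}
Write $\cX=V\sm X_{p^k}$ and $C=C_{p^k}$. Multiplication by the lift of $v_2$ in
Lemma \ref{lem:alpha-v2} gives compatible equivariant maps
\[
f_r:\Sigma^{2p^2-2}\tau_{\geq r}\cX\to\tau_{\geq r+2p^2}\cX
\]
covering $v_2:\Sigma^{2p^2-2}\cX\to\cX$. On the Tate cohomology of the homotopy
groups they induce multiplication by $t\mu$. The generators
$1,\lambda_1,\lambda_2,\lambda_1\lambda_2$ of $\pi_*\cX$ over $P(\mu)$ have degree
at most $2p^2+2p-2$. So $\mu:\pi_r\cX\to\pi_{r+2p^2}\cX$ is bijective for
$r\geq2p-1$, and hence $f_{2p-1}$ induces an equivalence on Tate constructions.

Let $Z$ be the cofiber of $f_{2p-1}$, so that $Z^{tC}\simeq0$. There is an
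equivariant map $Z\to W\sm X_{p^k}$. Its cofiber is the cofiber of a map
\[
\Sigma^{2p^2-2}\tau_{\leq2p-2}\cX\to\tau_{\leq2p^2+2p-2}\cX.
\]
Since $\tau_{\leq2p-2}\cX=H\F_p$, this cofiber has homotopy only in degrees
$\leq2p^2+2p-2$, and the same is true of its homotopy fixed points. So in the
stated range every element of $W_eX_{p^k}^{hC}$ comes from $\pi_eZ^{hC}$, and
therefore maps to zero in the Tate construction.
\end{proof}

\begin{theorem}\label{thm:torsion-free}
Multiplication by $v_2$ is injective on $V_e\TR$ for all $e\geq2p$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:untwist}, the cofiber of
$W\sm\varphi:W\sm X_{p^k}\to W\sm X_{p^{k+1}}^{tC_p}$ has homotopy only in degrees
$\leq(2p-2)+(2p^2-1)$. This remains true after taking homotopy fixed points. The
$k$th component of $\can$ factors through $X_{p^k}^{tC_{p^k}}$, so Lemma
\ref{lem:can} applies to it. Thus on $W_e$ with $e\geq2p^2+2p-1$, the map
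$\varphi$ in the definition of $\TR$ is an isomorphism and $\can$ is zero. It
follows that $W_e\TR=0$ in this range. Now use the exact sequence
\[
W_{e+2p^2-1}\TR\to V_e\TR\xrightarrow{v_2}V_{e+2p^2-2}\TR.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:criterion}
Let $x\in\pi_eV$ with $e\geq2p$. If $x$ has nonzero image in $V_eX_p^{hC_p}$, then
$v_2^Nx\neq0$ for all $N\geq0$.
\end{corollary}
\begin{proof}
By \eqref{eq:ring-maps}, $x$ is nonzero in $V_e\TR$. Apply Theorem
\ref{thm:torsion-free} $N$ times.
\end{proof}

\section{Survival of $v_2^N\beta_1^{p-2}$}\label{sec:survival}

Throughout this section $\cX=V\sm X_p$, with its action of $C_p$. Our goal is to
show that $\beta_1^{p-2}$ is nonzero in $\pi_*\cX^{hC_p}$. The homotopy of $\cX$
consists of $1$ and $\lambda_1$, followed for each $m\geq1$ by a cluster of four
classes:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc}
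\text{class}&\lambda_2\mu^{m-1}&\mu^m&\lambda_1\lambda_2\mu^{m-1}&\lambda_1\mu^m\\\hline
\text{degree}&2p^2m-1&2p^2m&2p^2m+2p-2&2p^2m+2p-1
\end{array}
\]
We will use the long gaps between clusters, and the first two rows of each
cluster. For $m\geq0$ put
\[
\cX_m=\tau_{\geq2p^2m-1}\cX,\qquad G_m=\tau_{\leq2p^2m}\cX_m,\qquad
\Gamma_m=\pi_*G_m^{tC_p}.
\]
Thus $G_0=H\F_p$, and for $m\geq1$ the homotopy of $G_m$ is spanned by
$\lambda_2\mu^{m-1}$ and $\mu^m$.

The product on $\cX$ lifts uniquely to equivariant pairings
$\cX_m\sm\cX_{m'}\to\cX_{m+m'}$, because of the gap below degree
$2p^2(m+m')-1$. These descend uniquely to pairings
$G_m\sm G_{m'}\to G_{m+m'}$, because $\pi_r\cX=0$ for $2p^2m<r<2p^2m+2p-2$. By
uniqueness, $\Gamma=\bigoplus_m\Gamma_m$ is an associative and graded commutative
ring.

\begin{lemma}\label{lem:Gamma}
We have $\Gamma=E(u,\lambda)\otimes P(t^{\pm1},\mu)$, where $\lambda\in\Gamma_1$
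is any class represented by $\lambda_2$.
\end{lemma}
\begin{proof}
It suffices to show that $d_2(\lambda_2)=0$ in the Tate spectral sequence for
$\cX$, since the two-row spectral sequence for each $\Gamma_m$ then collapses.
Otherwise $d_2(\lambda_2)\doteq t\mu$, and
$E_3=E(u,\lambda_1)\otimes P(t^{\pm1})$. The only remaining differential is
$d_{2p}$, which vanishes on $t^{-p}$ by the Leibniz rule. So $t^{-p}$ would detect
a nonzero element of $V_{2p}X_p^{tC_p}$. This group is zero by Lemma
\ref{lem:untwist}.
\end{proof}

Let $\theta:\Gamma\to P(t^{\pm1},\mu)$ be the ring homomorphism that kills $u$ and
$\lambda$. It vanishes on all elements of odd degree.

\begin{definition}
A degree $e$ is \emph{admissible of type $(m,i)$} if $e=2p^2m-2i$ with $m\geq1$
and $0\leq i\leq p^2-p$.
\end{definition}

Suppose $e$ is admissible of type $(m,i)$. The cofiber of $\cX_m\to\cX$ has
homotopy only in degrees $\leq2p^2(m-1)+2p-1<e$. So
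$\pi_e\cX_m^{hC_p}\to\pi_e\cX^{hC_p}$ is an isomorphism, and we obtain a
homomorphism
\[
\pi_e\cX^{hC_p}\cong\pi_e\cX_m^{hC_p}\to\Gamma_m\xrightarrow{\theta}
\F_p\{t^i\mu^m\},
\]
which we also call $\theta$. If $x$ and $y$ have degrees of types $(m,i)$ and
$(m',i')$, then
\begin{equation}\label{eq:mult}
\theta(xy)=\theta(x)\theta(y)\qquad\text{provided }i+i'\leq p^2-p.
\end{equation}
The degrees of $v_2$ and $\beta_1$ have types $(1,1)$ and $(1,p+1)$. By Lemma
\ref{lem:alpha-v2}, $\theta(v_2)=t\mu$. It remains to compute $\theta(\beta_1)$.

Let $K=\tau_{\leq2p-1}\cX$, whose homotopy is spanned by $1$ and $\lambda_1$. The
cofiber sequence $G_1\to\tau_{\leq2p^2}\cX\to K$ gives a boundary map
\[
\partial:\pi_*K^{tC_p}\to\Gamma_1
\]
of degree $-1$. It is a derivation, since it is the first differential for the
multiplicative filtration $\tau_{>2p^2}\cX\to\cX_1\to\cX$. Here $\pi_*K^{tC_p}$
acts on $\Gamma_1$ through $\Gamma_0$.

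The Tate spectral sequence for $K$ has two rows, so by the Leibniz rule each
$t^{pr}$, $r\in\Z$, lifts to a class $T_r\in\pi_*K^{tC_p}$. The element
$\partial T_r$ has odd degree, so
\begin{equation}\label{eq:linear}
\theta\partial(x\,T_r)=\theta\partial(x)\,t^{pr}\qquad\text{for all }
x\in\pi_*K^{tC_p}.
\end{equation}
We write $\lambda_1t^r\in\pi_*K^{tC_p}$ for the classes coming from the upper row.

\begin{lemma}\label{lem:epsilon}
There is an element $\epsilon\in\pi_{2p-1}\cX^{tC_p}$ with nonzero image in
$\pi_{2p-1}G_0^{tC_p}=\F_p\{ut^{-p}\}$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:v1}, $v_1=0$ in $\pi_q(X_1/p)$. So there is a class
$x\in V_{2p-1}X_1$ with $j_1(x)=1\in\pi_0(X_1/p)$. Let $\epsilon=\varphi(x)$. Then
$j_1(\epsilon)=1$ in $\pi_0(X_p^{tC_p}/p)$.

Suppose that $\epsilon$ maps to zero in $\pi_*G_0^{tC_p}$. Then it lifts to
$(\tau_{\geq2p-1}\cX)^{tC_p}$. Consider the equivariant composite
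\[
\tau_{\geq2p-1}\cX\to\cX\xrightarrow{j_1}\Sigma^{2p-1}X_p/p\to
\Sigma^{2p-1}H\F_p,
\]
where the last map is Postnikov truncation. For connectivity reasons it is
determined by its effect on $\pi_{2p-1}$. By Lemma \ref{lem:v1}, multiplication by
$v_1$ is injective on $\pi_0(X_p/p)=\F_p$, so $j_1$ vanishes on $V_{2p-1}X_p$.
Hence the composite is equivariantly null, and $j_1(\epsilon)$ maps to zero in
$\hat H^0(C_p;\F_p)$. This contradicts $j_1(\epsilon)=1$.
\end{proof}

\begin{lemma}\label{lem:d-lambda}
We have $\theta\partial(\lambda_1)\neq0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:untwist}, $\pi_{2p^2-2}\cX^{tC_p}=0$. So the lift of $v_2$ to
$\cX_1^{tC_p}$ maps to zero in $\pi_*\cX^{tC_p}$, and its image $t\mu\in\Gamma_1$
has the form $\partial(x)$ for some $x\in\pi_{2p^2-1}K^{tC_p}$. By
\eqref{eq:linear}, $\theta\partial(x\,T_{p-1})\neq0$. This shows that
$\theta\partial$ is nonzero on $\pi_{2p-1}K^{tC_p}$.

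By Lemma \ref{lem:epsilon}, the group $\pi_{2p-1}K^{tC_p}$ is spanned by
$\lambda_1$ and the image of $\epsilon$. The latter is in the kernel of
$\partial$, as it comes from $\cX^{tC_p}$. So $\theta\partial$ must be nonzero on
$\lambda_1$.
\end{proof}

\begin{proposition}\label{prop:beta1}
We have $\theta(\beta_1)\doteq t^{p+1}\mu$.
\end{proposition}
\begin{proof}
Let $b=|\beta_1|$. Since $b>2p-1$, the unit $S\to\cX$ induces a map of cofiber
sequences of spectra with $C_p$-action
\[
\xymatrix{
\tau_{[b,2p^2]}S\ar[r]\ar[d]&\tau_{\leq2p^2}S\ar[r]\ar[d]&\tau_{<b}S\ar[d]\\
G_1\ar[r]&\tau_{\leq2p^2}\cX\ar[r]&K.
}
\]
Restrict the class $z$ of Lemma \ref{lem:bracket} from $S^1$ to $C_p$, and let
$\bar z\in\pi_{b+1}K^{tC_p}$ be its image. By naturality,
$\theta(\beta_1)\doteq\theta\partial(\bar z)$.

We claim that $\bar z=\lambda_1t^{2p-p^2}$. The right vertical map factors through
$\tau_{\leq2p-1}S=\tau_{\leq q-1}S$. In $(\tau_{\leq q-1}S)^{tC_p}$, the class $z$
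is the image of $t^{-(p-1)^2}$ under the map induced by
\[
\Sigma^{q-1}H\Z_p\xrightarrow{\alpha_1}\tau_{[1,q-1]}S\to\tau_{\leq q-1}S.
\]
The resulting map $\Sigma^{q-1}H\Z_p\to K$ lifts uniquely to
$\tau_{\geq1}K=\Sigma^{q+1}H\F_p$. The mod $p$ cohomology of $H\Z_p$ vanishes in
degrees 1 and 2, so this lift is reduction mod $p$ followed by multiplication by
a class in $H^2(C_p;\pi_{2p-1}K)$. Evaluating on $1$ and using Lemma
\ref{lem:alpha-v2} shows that this class is $t\lambda_1$. Hence
$\bar z=\lambda_1t^{1-(p-1)^2}$, as claimed.

So $\bar z=\lambda_1T_{2-p}$, and $\theta\partial(\bar z)\neq0$ by
\eqref{eq:linear} and Lemma \ref{lem:d-lambda}.
\end{proof}

\begin{theorem}\label{thm:periodic}
For $p\geq5$ and all $N\geq 0$, the element $v_2^N\beta_1^{p-2}$ is nonzero in
$\pi_*(S/(p,v_1))$.
\end{theorem}
\begin{proof}
We have $(p-2)(p+1)=p^2-p-2$, so \eqref{eq:mult} and Proposition \ref{prop:beta1}
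give
\[
\theta(\beta_1^{p-2})\doteq(t^{p+1}\mu)^{p-2}\neq0.
\]
Thus $\beta_1^{p-2}$ is nonzero in $V_*X_p^{hC_p}$, and Corollary
\ref{cor:criterion} applies.
\end{proof}

\section{Products of beta elements}\label{sec:products}

\begin{theorem}\label{thm:products}
Let $p\geq 5$ and $2\leq m\leq p-2$. Then
$\beta_{s_1}\beta_{s_2}\cdots\beta_{s_m}$ is nonzero in $\pi_*(S)$ if and only if
none of $s_1,\dots,s_m$ is divisible by $p$.
\end{theorem}
\begin{proof}
The ``only if'' direction is Toda's. If $p\mid s_1$, choose $c\in\{1,2\}$ so that
$d=s_1+s_2-c$ is prime to $p$. Then \eqref{eq:toda} gives
$cd\,\beta_{s_1}\beta_{s_2}=0$.

Now suppose that $A=s_1\cdots s_m$ is prime to $p$. We show that the product has
nonzero image in $\pi_*V$. Let $s=s_1+\dots+s_m$. By Lemma \ref{lem:expansion},
including the relation $\kappa^2=0$, there is an integer $B$ such that
\[
v_2\cdot\beta_{s_1}\cdots\beta_{s_m}=v_2^{s-m}x,\qquad\text{where}\quad
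x=A\,v_2\beta_1^m+B\,\kappa\beta_1^{m-1}\in\pi_*V.
\]
By Corollary \ref{cor:criterion}, it suffices to show that $x$ is nonzero in
$V_*X_p^{hC_p}$.

The degree of $\kappa$ is admissible of type $(2,p+2)$, and $2(p+2)\leq p^2-p$. So
\eqref{eq:mult} gives $\theta(\kappa)^2=\theta(\kappa^2)=0$, and hence
$\theta(\kappa)=0$. The degree of $x$ is admissible of type $(m+1,\,m(p+1)+1)$,
because $m(p+1)+1\leq p^2-p-1$. Using \eqref{eq:mult} and Proposition
\ref{prop:beta1}, we conclude that
\[
\theta(x)=A\,\theta(v_2)\,\theta(\beta_1)^m\neq0.\qedhere
\]
\end{proof}

\begin{remark}\label{rmk:limit}
By \eqref{eq:toda2}, the conclusion of Theorem \ref{thm:products} is false for
$m\geq p+1$. We do not know whether it holds for $m=p-1$ or $m=p$, or whether
$\beta_1^{p-1}$ is $v_2$-periodic in $\pi_*V$. The degree of $\beta_1^{p-1}$ is
just outside the admissible range, so the gap in $V_*X_p$ no longer protects it
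from differentials. The factors $X_{p^k}^{hC_{p^k}}$ of $\TR$ with $k\geq2$ may
detect more.
\end{remark}

\section{The telescope conjecture for $S/(p,v_1)$}\label{sec:telescope}

Finally, we compare these results with what can be seen $K(2)$-locally. Write
$E_2(V)$ for the Adams-Novikov $E_2$ page of $V$. The Adams-Novikov spectral
sequence for $L_2V=L_{K(2)}V$ converges and has $E_2$ page $v_2^{-1}E_2(V)$. For
$p\geq5$ this vanishes above filtration 4, and in filtration 4 it is concentrated
in internal degrees divisible by $(p+1)q$; see \cite[Theorem 6.3.22]{green}.

\begin{corollary}\label{cor:telescope}
Let $p\geq5$.
\begin{enumerate}
\item The classes $\beta_1^2,\dots,\beta_1^{p-2}$ are nonzero elements of the
kernel of $v_2^{-1}\pi_*V\to\pi_*L_{K(2)}V$.
\item If $3\leq m\leq p-2$ and $p\nmid s_1\cdots s_m$, then
$\beta_{s_1}\cdots\beta_{s_m}$ is a nonzero element of the kernel of
$\pi_*S\to\pi_*L_2S$.
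\item The product $\beta_1^2\beta_s$ is zero on the Adams-Novikov $E_2$ page for
the sphere for all large $s$. As $s\to\infty$ through integers prime to $p$, the
Adams-Novikov filtration of the nonzero element $\beta_1^2\beta_s\in\pi_*S$ tends
to infinity.
\end{enumerate}
\end{corollary}
\begin{proof}
The nonvanishing statements are Theorems \ref{thm:periodic} and
\ref{thm:products}. The class $\beta_a$ has filtration 2 and internal degree
$a(p+1)q-q$. So the product $\beta_a\beta_b\in E_2(V)$ has filtration 4 and
internal degree congruent to $-2q$ mod $(p+1)q$, and it is therefore $v_2$-power
torsion. Every class in filtration $>4$ is also $v_2$-power torsion. It follows
that $\beta_a\beta_b$ vanishes in $\pi_*L_2V$, which proves (1). It also follows
that the filtration of $v_2^N\beta_a\beta_b\in\pi_*V$ tends to infinity with $N$.
Statements (2) and (3) now follow from the formula
\[
\beta_a\beta_b\beta_s=jj_1(v_2^s\beta_a\beta_b),
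\]
which holds both in homotopy and on $E_2$ pages.
\end{proof}

\end{document}
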